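\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{note}{Note}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pf}[1]{\bigskip\noindent{\bf Proof of #1:}\par\nopagebreak}

\title{Mass Function and Multifractal Spectra\\ of Burgers Turbulence in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inviscid Burgers equation in $\R^d$, or adhesion model, started from a Gaussian potential velocity field with Hurst exponent $H\in(0,1)$. We prove that, at any given positive time, all the mass is carried by points, and that a bounded region contains $M^{-H+o(1)}$ points of mass at least $M$. The exponent does not depend on $d$, as conjectured by Vergassola, Dubrulle, Frisch and Noullez in 1994. We deduce the Hausdorff, large deviation and Legendre spectra of the mass distribution, which coincide, and the Hausdorff spectrum of the inverse Lagrangian map. We also show that the regular Lagrangian points form a set of dimension $dH$.
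\end{abstract}

\section{Introduction and background}

When a function or a measure is made of jumps, its regularity at a point is often decided by how fast the large jumps approach that point. Jaffard \cite{Jaf} obtained the multifractal spectrum of L\'evy processes in this way. Le Gu\'evel and L\'evy V\'ehel \cite{LGLV} treated multistable processes by the following scheme. The process is a series whose $i$-th jump has size about $i^{-1/\alpha}$. A covering argument on dyadic cells shows that the jumps of a given size are well spread. The exponent at a point is its rate of approximation by the jumps divided by $\alpha$, and a ubiquity theorem gives the dimension of the level sets. The large deviation spectrum is found by counting cells.

We apply this scheme to Burgers turbulence, where no series representation is given and the jumps are strongly dependent. In cosmology, the inviscid Burgers equation is known as the adhesion model for the formation of large structures \cite{GSS}; see \cite{BK} for a survey. A central question is the \emph{mass function}: how many lumps of mass at least $M$ are produced from a rough Gaussian initial velocity with Hurst exponent $H$? Following the one-dimensional work \cite{SAF}, Vergassola, Dubrulle, Frisch and Noullez \cite{VDFN} conjectured, from simulations and heuristics, that this number grows like $M^{-H}$ as $M\to0$ in every dimension $d$. The Press--Schechter argument \cite{PS} gives instead the exponent $1-(1-H)/d$, which is larger when $d\ge2$. Later simulations may be found in \cite{VB}.

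The rigorous results that we know of concern $d=1$. For Brownian data, Sinai \cite{Sin} showed that the regular Lagrangian points, which are the particles not yet absorbed in a shock, have dimension $1/2$. Bertoin \cite{Ber} described the inverse Lagrangian map through a subordinator, whose spectrum follows from \cite{Jaf}; the ``bifractal'' scaling of its moments was studied in \cite{AFNB}. For fractional Brownian data, the dimension of the regular points is $H$. The lower bound is due to Handa \cite{Han} and the upper bound to Molchan \cite{Mol}, whose work is the closest to ours. To our knowledge, none of the four theorems below was known for any $H$ when $d\ge2$.

The model is built from the following data:
\begin{itemize}
\item an integer $d\ge1$, an exponent $H\in(0,1)$, and $\sigma=d/2+1+H$;
\item an even measurable function $\kappa$ on $\R^d$ such that, for some $c_0,C_0>0$,
\begin{equation}\label{spec}
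\kappa_0(\xi):=c_0(1+|\xi|^2)^{-\sigma}\le\kappa(\xi)\le C_0|\xi|^{-2\sigma};
\end{equation}
\item a real centred Gaussian field $\psi$ on $\R^d$ with covariance
\[
\E\,\psi(a)\psi(b)=\int (e^{i\xi\cdot a}-1-i\xi\cdot a)(e^{-i\xi\cdot b}-1+i\xi\cdot b)\,\kappa(\xi)\,d\xi .
\]
\end{itemize}
The initial velocity is $\nabla\psi$. The scale invariant model of \cite{VDFN} is the case $\kappa(\xi)=|\xi|^{-2\sigma}$. For $d=1$, it makes $\nabla\psi$ a fractional Brownian motion.

Fix a time $t>0$ and set
\[
\varphi(a)=\frac{|a|^2}{2}+t\psi(a),\qquad \Phi(x)=\max_{a\in\R^d}\big(x\cdot a-\varphi(a)\big).
\]
The vanishing viscosity solution of $\partial_tu+(u\cdot\nabla)u=0$ is $u(x,t)=(x-\nabla\Phi(x))/t$. The subdifferential $\partial\Phi$ is the \emph{inverse Lagrangian map}. The \emph{mass distribution} is
\[
\rho(E)=|\partial\Phi(E)|,\qquad E\subset\R^d \text{ Borel},
\]
where $|\cdot|$ denotes Lebesgue measure. Equivalently, $\rho$ is the image of Lebesgue measure under the gradient of the convex hull of $\varphi$. This is the convention of \cite{VDFN,VB}, also called the geometrical adhesion model. Since $t^2\kappa$ satisfies a bound of the form \eqref{spec}, we take $t=1$ from now on.

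The main new step is Lemma \ref{lemkey}, which replaces the series representation of \cite{LGLV}. It bounds the $p$-th powers of the masses for every $p>H$, by packing disjoint prisms in Gaussian space.

Balls $B(x,r)$ are open, and $B_R=B(0,R)$. The letters $c,C$ denote positive constants that may change from line to line. We write $\dim_H$ for Hausdorff dimension, with $\dim_H\emptyset=-\infty$, and $\Hm^s$ for Hausdorff measure.

\section{Mass function}

For a finite convex function $F$ on $\R^k$, the map $E\mapsto|\partial F(E)|$ is a locally finite Borel measure, the Monge--Amp\`ere measure of $F$. Its restriction to an open set depends only on the values of $F$ in that set. Locally uniform convergence of convex functions implies vague convergence of their measures \cite[Chapter 1]{Gut}.

We shall also need these measures along lines. For $1\le k\le d$, write $x=(y,z)$ and $a=(a',a'')$ in $\R^k\times\R^{d-k}$. If $F$ is convex on $\R^d$, let $\mu[F,z]$ be the Monge--Amp\`ere measure of $y\mapsto F(y,z)$. When $k=d$, the variable $z$ and the integrals over $z$ are to be omitted, so that $\mu[\Phi]=\rho$.

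For a measure $\mu$ on $\R^k$, a bounded open set $U$ and $0<p<1$, put
\[
S_p(\mu,U)=\sum_{y\in U}\mu(\{y\})^p
\]
if $\mu$ is purely atomic on $U$, and $S_p(\mu,U)=\infty$ otherwise. By concavity, disjoint Borel subsets $Q_j$ of $U$ satisfy
\begin{equation}\label{sub}
\sum_j\mu(Q_j)^p\le S_p(\mu,U).
\end{equation}
We say that $\mu$ \emph{has index $H$} if the following two properties hold for every $R$:
\begin{itemize}
\item[(A)] $S_p(\mu,B_R)<\infty$ for every $p\in(H,1)$;
\item[(B)] for every $H'\in(0,H)$, there is $c>0$ such that $\mu(B(y,r))\ge cr^{k/H'}$ whenever $|y|\le R$ and $0<r\le1$.
\end{itemize}

\subsection{Main result}

\begin{theo}\label{thmass}
Almost surely, $\rho$ is purely atomic and, for every non-empty bounded open set $U\subset\R^d$,
\[
\lim_{M\to0}\frac{\log\#\{x\in U:\rho(\{x\})\ge M\}}{\log(1/M)}=H .
\]
\end{theo}

The theorem identifies the exponent. It says nothing about constants or logarithmic corrections. We split its proof into six lemmas, in which $X$ is a stationary centred Gaussian field with spectral density $\kappa_0$.

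\begin{lem}\label{lemreg}
Almost surely, $\varphi$ is $\mathcal C^1$, its gradient is locally $H'$-H\"older for every $H'<H$, and $\varphi(a)\sim|a|^2/2$ at infinity. On a suitable probability space, $\varphi$ differs by a random affine function from $\chi-X$, where $\chi$ is a $\mathcal C^1$ field independent of $X$.
\end{lem}

\begin{lem}\label{lemkey}
Let $p\in(H,1)$ and $R\ge1$. There is a constant $C$ with the following property. Let $\A\subset\overline B_R$ be any finite non-empty set, let $\chi:\A\to\R$ be any deterministic function, and put
\[
F(x)=\max_{a\in\A}\big(x\cdot a-\chi(a)+X(a)\big).
\]
Then, for each $K\ge1$, there is an event $G$ with $\P(G^c)\le C/K$ such that, for all $k$, all $z$ and all bounded open $U\subset\R^k$,
\[
\E\big[\mathbf 1_G\,S_p(\mu[F,z],U)\big]\le Ce^K|U| .
\]
\end{lem}

\begin{lem}\label{lemlsc}
If $\mu_n\to\mu$ vaguely, then $S_p(\mu,U)\le\liminf_n S_p(\mu_n,U)$.
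\end{lem}

\begin{lem}\label{lemsum}
Almost surely, for all $k$, $R$ and $p\in(H,1)$,
\[
\int_{|z|<R}S_p(\mu[\Phi,z],B_R)\,dz<\infty .
\]
The same holds after any permutation of the coordinates.
\end{lem}

\begin{lem}\label{lemlow}
Almost surely, $\mu[\Phi,z]$ satisfies {\rm(B)} for all $k$ and all $z$.
\end{lem}

\begin{lem}\label{lemdense}
Let $\mu$ be a measure of index $H$ on $\R^k$, and let $R,\varepsilon>0$. Divide $\R^k$ into a grid of half-open cubes of side $r$. As $r\to0$, the number of cubes that meet $B_R$ and contain no atom of mass at least $r^{k/H+\varepsilon}$ is $O(r^{-k+(1-H)\varepsilon/2})$.
\end{lem}

\subsection{Proofs of the lemmas}

\pf{Lemma \ref{lemreg}}
The upper bound in \eqref{spec} gives $\E|\nabla\psi(a)-\nabla\psi(b)|^2\le C|a-b|^{2H}$, and $\nabla\psi(0)=0$. Kolmogorov's criterion gives the H\"older regularity. Dudley's bound gives $\E\sup_{B_R}|\nabla\psi|\le CR^H$. By Markov's inequality and the Borel--Cantelli lemma along $R=2^j$, we get $|\nabla\psi(a)|=o(|a|)$ at infinity.

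Let $\psi_1$ be independent of $X$ and defined like $\psi$, with $\kappa-\kappa_0$ in place of $\kappa$. The argument above shows that $\psi_1$ and $X$ are $\mathcal C^1$. The field
\[
\psi_1(a)-\big(X(a)-X(0)-\nabla X(0)\cdot a\big)
\]
has the same covariance as $\psi$. Take $\chi(a)=|a|^2/2+\psi_1(a)$. \qed

\pf{Lemma \ref{lemkey}}

\noindent$\bullet$ \underline{Two auxiliary fields.}
Let $g(\xi)=(1+|\xi|^2)^{-(d+1+p)/2}$, and let $Y$ be a stationary centred Gaussian field with spectral density $g$. Denote by $\Sigma$ and $\Gamma$ the covariance matrices of $X$ and $Y$ on $\A$. Both are positive definite, because the spectral densities are positive. Let $\gamma$ be the density of the vector $X_\A=(X(a))_{a\in\A}$.

Realize $X$ by filtering a white noise with the multiplier $\sqrt{\kappa_0}$. Let $Z$ be obtained from the same noise with the multiplier $g/\sqrt{\kappa_0}$. Then $\E\,Z(a)X(b)=\Gamma_{ab}$, and $Z$ is stationary with spectral density
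\[
g^2/\kappa_0=c_0^{-1}(1+|\xi|^2)^{-d/2-(p-H)} .
\]
Since $p>H$, the field $Z$ has finite variance $v_0$, and $\E|Z(a)-Z(b)|^2\le C|a-b|^{2(p-H)}$. Hence $\E\sup_{\overline B_R}|Z|<\infty$. This is the only place where $p>H$ is used.

Define
\[
W=\Big\{w\in\R^\A:\max_{a\in\A}(\Gamma\Sigma^{-1}w)_a\le K\Big\},\qquad G=\{X_\A\in W\}.
\]
We have $(\Gamma\Sigma^{-1}X_\A)_a=\E[Z(a)\mid X_\A]\le\E[\sup_{\overline B_R}|Z|\mid X_\A]$. Markov's inequality gives $\P(G^c)\le C/K$.

If $\pi$ is a probability vector on $\A$, then $\pi^T\Gamma\Sigma^{-1}\Gamma\pi$ is the variance of $\E[\sum_a\pi_aZ(a)\mid X_\A]$, so it is at most $v_0$. For $w\in W$, it follows that
\begin{equation}\label{ratio}
\frac{\gamma(w+\Gamma\pi)}{\gamma(w)}=\exp\Big(-\pi^T\Gamma\Sigma^{-1}w-\tfrac12\pi^T\Gamma\Sigma^{-1}\Gamma\pi\Big)\ge e^{-K-v_0/2}.
\end{equation}

\noindent$\bullet$ \underline{Reduction to simplices.}
Fix $k$ and $z$, and define $n(y)\in\R^\A$ by
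\[
n_a(y)=y\cdot a'+z\cdot a''-\chi(a).
\]
Call $T=\{a_0,\dots,a_k\}\subset\A$ a \emph{simplex} if the matrix $A_T$ with rows $a_i'-a_0'$, $1\le i\le k$, is invertible. One enumeration is fixed for each $T$. Let $E_T$ be the event that, for some $y\in U$, all the points of $T$ maximize $a\mapsto X(a)+n_a(y)$.

The function $F(\cdot,z)$ is piecewise affine, so $\mu[F,z]$ is purely atomic. Its mass at $y$ is the volume of the convex hull of the points $a'$, where $a$ runs over the maximizers. If this volume is positive, the hull is covered by the convex hulls of the projections of the simplices made of maximizers. A given simplex can consist of maximizers for at most one $y$. Therefore
\begin{equation}\label{simp}
S_p(\mu[F,z],U)\le\sum_T|\det A_T|^p\,\mathbf 1_{E_T}.
\end{equation}

Fix $T$, and let $D_Tw=(w_{a_i}-w_{a_0})_{1\le i\le k}$. Write $\widehat w$ for the vector $w$ with the coordinates $a_1,\dots,a_k$ deleted. The linear map $w\mapsto(D_Tw,\widehat w)$ has determinant $\pm1$. Let $w_T(y,v)$ be the vector $w$ defined by
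\[
D_Tw=-D_Tn(y),\qquad \widehat w=v .
\]
The first equation says that $w+n(y)$ is constant on $T$. Let $\Omega_T(y)$ be the set of those $v$ for which $w=w_T(y,v)$ lies in $W$ and $w+n(y)$ is maximal on $T$. Put
\[
I_T(y)=\int_{\Omega_T(y)}\gamma(w_T(y,v))\,dv .
\]
As $D_Tn(y)=A_Ty+\text{constant}$, the affine bijection $(y,v)\mapsto w_T(y,v)$ has Jacobian $|\det A_T|$. Thus
\begin{equation}\label{kac}
\P(G\cap E_T)=|\det A_T|\int_UI_T(y)\,dy .
\end{equation}

\noindent$\bullet$ \underline{Disjoint prisms.}
Now fix $y$. Let $\Delta=\{\lambda\in(0,1)^k:\sum\lambda_i<1\}$. For $\lambda\in\Delta$, set $\pi_T(\lambda)=e_{a_0}+D_T^{\,T}\lambda$, where $(e_a)$ is the canonical basis of $\R^\A$ and $D_T^{\,T}$ is the transpose of $D_T$. This is a probability vector whose support is exactly $T$. Consider the prism
\[
\Pi_T=\{w_T(y,v)+\Gamma\pi_T(\lambda):\ \lambda\in\Delta,\ v\in\Omega_T(y)\}\subset\R^\A .
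\]
The prisms of distinct simplices are disjoint. Indeed, suppose that $w+\Gamma\pi=\widetilde w+\Gamma\widetilde\pi$, where $\pi$ is carried by maximizers of $w+n(y)$ and $\widetilde\pi$ by maximizers of $\widetilde w+n(y)$. Then
\[
(w+n(y))\cdot(\pi-\widetilde\pi)\ge0\ge(\widetilde w+n(y))\cdot(\pi-\widetilde\pi).
\]
Subtracting, we find $0\le(w-\widetilde w)\cdot(\pi-\widetilde\pi)=-(\pi-\widetilde\pi)^T\Gamma(\pi-\widetilde\pi)$. So $\pi=\widetilde\pi$, and the two supports agree.

In the coordinates $(D_Tw,\widehat w)$, the parametrization of $\Pi_T$ by $(\lambda,v)$ is block triangular, with diagonal blocks $D_T\Gamma D_T^{\,T}$ and the identity. Its Jacobian is $J_T=\det(D_T\Gamma D_T^{\,T})$. Using \eqref{ratio} and $|\Delta|=1/k!$, we obtain
\begin{equation}\label{pack}
1\ge\sum_T\int_{\Pi_T}\gamma\ \ge\ \frac{e^{-K-v_0/2}}{k!}\sum_TJ_T\,I_T(y).
\end{equation}

\noindent$\bullet$ \underline{Lower bound for $J_T$.}
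The number $J_T$ is the covariance determinant of $(Y(a_i)-Y(a_0))_{1\le i\le k}$, hence the product of the successive conditional variances. The $i$-th factor is the variance of $Y(a_i)$ minus a linear combination of $Y(a_0),\dots,Y(a_{i-1})$. Let $r_i=\min_{j<i}|a_i-a_j|$, which is at most $2R$. By Lemma \ref{lempitt} in the Appendix, this factor is at least $cr_i^{1+p}$.

On the other hand, row operations allow us to replace each row $a_i'-a_0'$ of $A_T$ by $a_i'-a_j'$, for any choice of $j<i$. Hadamard's inequality then gives $|\det A_T|\le\prod_ir_i$. So
\begin{equation}\label{lnd}
J_T\ge c\,|\det A_T|^{1+p}.
\end{equation}
Combining \eqref{simp}, \eqref{kac}, \eqref{lnd} and \eqref{pack}, in this order,
\[
\E\big[\mathbf 1_GS_p(\mu[F,z],U)\big]\le\int_U\sum_T|\det A_T|^{1+p}I_T(y)\,dy\le Ce^K|U| .
\]
No constant depends on $\A$, $\chi$ or $z$. \qed

\pf{Lemma \ref{lemlsc}}
Let $V$ be a finite number larger than the right-hand side. Pass to a subsequence along which $S_p(\mu_n,U)\le V$. List the atoms $y_{n,i}$ of $\mu_n$ in $U$ by decreasing mass $m_{n,i}$, adding zero masses if necessary. Then $m_{n,i}\le(V/i)^{1/p}$, which is summable in $i$.

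After a diagonal extraction, $m_{n,i}\to m_i$ and $y_{n,i}\to y_i\in\overline U$ for every $i$. By dominated convergence, $\mu$ agrees on $U$ with $\sum_im_i\delta_{y_i}$. By Fatou's lemma, $\sum_im_i^p\le V$. Merging atoms with the same position can only decrease this sum. \qed

\pf{Lemma \ref{lemsum}}
Adding an affine function to $\varphi$ translates $\Phi$ and adds a constant to it. The statement, which concerns all $R$, is unaffected. By Lemma \ref{lemreg}, we may take $\varphi=\chi-X$ and condition on $\chi$. Since the masses are locally bounded, it is enough to treat rational $p$ and integer $R$. Lemma \ref{lemlsc} ensures that the integrands below are measurable.

Fix an integer $R'$, and finite sets $\A_n$ increasing to a dense subset of $\overline B_{R'}$. The corresponding functions $F_n$ of Lemma \ref{lemkey} converge locally uniformly to
\[
\Phi_{R'}(x)=\max_{|a|\le R'}\big(x\cdot a-\varphi(a)\big).
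\]
Put $V_n=\int_{|z|<R}S_p(\mu[F_n,z],B_R)\,dz$. The event $G$ does not depend on $z$, so
\[
\P(V_n>\lambda)\le C/K+Ce^K/\lambda\qquad\text{for all }n,\ \lambda>0,\ K\ge1 .
\]
By Fatou's lemma, the same bound holds for $\P(\liminf V_n>\lambda)$. Letting $\lambda$ and then $K$ tend to infinity shows that $\liminf V_n<\infty$ almost surely.

Lemma \ref{lemlsc} and Fatou's lemma now give the desired conclusion for $\Phi_{R'}$, for all integers $R'$ at once. Since $\varphi$ is superlinear, $\Phi=\Phi_{R'}$ on $B_{2R}$ when $R'$ is large enough. Permuting the coordinates preserves \eqref{spec}, whence the last assertion. \qed

\pf{Lemma \ref{lemlow}}
Let $x=(y,z)$ range over a bounded set, and let $a$ be a maximizer in the definition of $\Phi(x)$. Then $a$ stays bounded and $\nabla\varphi(a)=x$. Hence there is $C\ge1$ such that
\[
\varphi(a+(v,0))\le\varphi(a)+y\cdot v+C|v|^{1+H'}\qquad(v\in\R^k,\ |v|\le1).
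\]
Using $a+(v,0)$ as a competitor in the definition of $\Phi(y+w,z)$ gives
\[
\Phi(y+w,z)\ge\Phi(x)+w\cdot a'+w\cdot v-C|v|^{1+H'} .
\]
For $|w|\le1$, take $v$ in the direction of $w$, with $|v|^{H'}=|w|/(2C)$. We get
\[
\Phi(y+w,z)\ge\Phi(x)+w\cdot a'+c|w|^{1+1/H'} .
\]
If $r\le1$ and $|b-a'|<cr^{1/H'}$, the convex function $w\mapsto\Phi(y+w,z)-b\cdot w$ is therefore larger on the sphere $|w|=r$ than at $0$. It has a minimum inside the sphere, so $b$ is a subgradient of $\Phi(\cdot,z)$ at some point of $B(y,r)$. These vectors $b$ fill a ball of radius $cr^{1/H'}$ in $\R^k$. \qed

\pf{Lemma \ref{lemdense}}
Let $M=r^{k/H+\varepsilon}$, and let $Q$ be one of the cubes to be counted. By (B), and because $\mu$ is purely atomic,
\[
cr^{k/H'}\le\mu(Q)\le M^{1-p}\sum_{y\in Q}\mu(\{y\})^p .
\]
Summing over $Q$ and using (A), we see that there are at most $CM^{1-p}r^{-k/H'}$ such cubes. As $p$ and $H'$ tend to $H$, the exponent of $r$ in this bound tends to $-k+(1-H)\varepsilon$. \qed

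\pf{Theorem \ref{thmass}}
By Lemmas \ref{lemsum} and \ref{lemlow} with $k=d$, the measure $\rho$ almost surely has index $H$. In particular, it is purely atomic. The number of its atoms in $U$ with mass at least $M$ is at most $M^{-p}S_p(\rho,U)$, for every $p\in(H,1)$.

Conversely, define $r$ by $M=r^{d/H+\varepsilon}$. For small $r$, the set $U$ contains at least $cr^{-d}$ cubes of the grid of side $r$. By Lemma \ref{lemdense}, at least half of them contain an atom of mass at least $M$. The lower limit in the theorem is thus at least $d/(d/H+\varepsilon)$, and $\varepsilon$ is arbitrary. \qed

\section{Hausdorff multifractal spectra}

For a measure $\mu$, let $\mu^*(y,r)$ be the mass of its largest atom in $B(y,r)$. Define the local exponent and the approximation rate by
\[
h_\mu(y)=\liminf_{r\to0}\frac{\log\mu(B(y,r))}{\log r},\qquad
\delta_\mu(y)=H\liminf_{r\to0}\frac{\log\mu^*(y,r)}{\log r}.
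\]
Clearly $h_\mu\le\delta_\mu/H$. The exponent of the inverse Lagrangian map is
\[
h_L(x)=\liminf_{r\to0}\frac{\log\diam\partial\Phi(B(x,r))}{\log r}.
\]
Wherever $h_L(x)<1$, it is also the pointwise H\"older exponent of the velocity $u(\cdot,t)$.

\subsection{Main result}

\begin{theo}\label{thH}
Almost surely, for every non-empty open set $U\subset\R^d$ and every real $h$,
\[
\dim_H\{x\in U:h_\rho(x)=h\}=
\begin{cases}
Hh&\text{if }0\le h\le d/H,\\
-\infty&\text{otherwise,}
\end{cases}
\]
\[
\dim_H\{x\in U:h_L(x)=h\}=
\begin{cases}
d-1+Hh&\text{if }0\le h\le1/H,\\
-\infty&\text{otherwise.}
\end{cases}
\]
\end{theo}

Three lemmas lead to this theorem. The first two are deterministic.

\begin{lem}\label{lemup}
If $\mu$ has index $H$ on $\R^k$, then $0\le h_\mu\le k/H$ everywhere, and $\dim_H\{h_\mu\le h\}\le Hh$ for every $h\ge0$.
\end{lem}

\begin{lem}\label{lemubi}
If $\mu$ has index $H$ on $\R^k$, then $\Hm^s(U\cap\{\delta_\mu\le s\})=\infty$ for every $s\in(0,k)$ and every non-empty open set $U$.
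\end{lem}

\begin{lem}\label{lemL}
Almost surely, $\dim_H\{h_L\le h\}\le d-1+Hh$ for every $h\ge0$.
\end{lem}

\subsection{Proofs of the lemmas}

\pf{Lemma \ref{lemup}}
The bounds on $h_\mu$ follow from local finiteness and from (B). Suppose that $h_\mu(y)<h'$. Then, for infinitely many $n$, one of the $3^k$ dyadic cubes of side $2^{-n}$ around $y$ has mass at least $3^{-k}2^{-nh'}$. By \eqref{sub} and (A), a bounded region contains $O(2^{nh'p})$ such cubes. Their triples cover $\{h_\mu<h'\}$ infinitely often in that region, so this set has dimension at most $h'p$. Let $h'\downarrow h$ and $p\downarrow H$. \qed

\pf{Lemma \ref{lemubi}}
We use the mass transference principle of Beresnevich and Velani \cite[Theorem 2]{BV} in the following form. Let $0<s<k$, and let $B(y_i,\ell_i)$ be balls in $\R^k$ with $\ell_i\to0$. If $\limsup B(y_i,\ell_i^{s/k})$ has full Lebesgue measure, then $\limsup B(y_i,\ell_i)$ has infinite $\Hm^s$ measure in every ball.

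Lemma \ref{lemdense} provides scales $r_j\downarrow0$ with the following property. Among the grid cubes of side $r_j$ that meet $B_j$, those with no atom of mass at least $r_j^{k/H+1/j}$ have total volume at most $2^{-j}$. In each of the other cubes, choose such an atom $V$, and attach to it the radius $\ell_j=(2\sqrt k\,r_j)^{k/s}$.

The ball $B(V,\ell_j^{s/k})$ contains the cube of $V$. By the Borel--Cantelli lemma, almost every point lies in such a ball for all large $j$. The principle therefore applies. If $y$ lies in infinitely many of the balls $B(V,\ell_j)$, then $\mu^*(y,\ell_j)\ge r_j^{k/H+1/j}$ for infinitely many $j$. This gives $\delta_\mu(y)\le s$. \qed

\begin{note}
By Lemma \ref{lemup}, the set $\{h_\mu<s/H\}$ is $\Hm^s$-null. Hence $h_\mu=\delta_\mu/H$ at $\Hm^s$-almost every point of $\{\delta_\mu\le s\}$. This is the counterpart of the formula $h=\delta/\alpha$ of \cite{LGLV}.
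\end{note}

\pf{Lemma \ref{lemL}}
Let $Q$ be a dyadic cube of side $r$, let $3Q$ be its closed concentric triple, and put $\ell(Q)=\diam\partial\Phi(3Q)$. We first show that $\ell=\ell(Q)$ can be detected along all the lines of one coordinate direction that cross $Q$.

Choose $x_0,x_1\in3Q$ and $b_j\in\partial\Phi(x_j)$ with $|b_1-b_0|=\ell$. After exchanging the indices if necessary, some coordinate vector $e_i$ satisfies $(b_1-b_0)\cdot e_i\ge\ell/\sqrt d$. The convex function
\[
f(x)=\Phi(x)-\Phi(x_0)-b_0\cdot(x-x_0)
\]
is non-negative. It is $\ell$-Lipschitz on $3Q$, so $f\le\ell D$ there, where $D=3\sqrt d\,r$. For $x\in Q$ and $\lambda>0$, the subgradient inequality at $x_1$ gives $f(x+\lambda e_i)\ge\lambda\ell/\sqrt d-\ell D$. With $\lambda=6\sqrt d\,D=18dr$, we obtain
\[
f(x+\lambda e_i)+f(x-\lambda e_i)-2f(x)\ge\frac{\lambda\ell}{\sqrt d}-3\ell D=\frac{\lambda\ell}{2\sqrt d}.
\]
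Let $\nu$ be the second derivative of $\Phi$ along the line $x+\R e_i$, that is, its one-dimensional Monge--Amp\`ere measure. The left-hand side is at most $\lambda\,\nu([x-\lambda e_i,x+\lambda e_i])$. So this segment has $\nu$-mass at least $\ell/(2\sqrt d)$, for every $x\in Q$.

On a given line, the segments attached to the different cubes of side $r$ have bounded overlap. Raise their masses to the power $p$, sum over the cubes, and integrate over the lines. By \eqref{sub} and Lemma \ref{lemsum} with $k=1$,
\[
r^{d-1}\sum_{Q\subset B_R}\ell(Q)^p\le C,
\]
with a random constant $C$ that does not depend on $r\le1$. Thus $O(r^{-(d-1)-h'p})$ of these cubes satisfy $\ell(Q)\ge r^{h'}$. A point of $B_R$ with $h_L<h'$ lies in such a cube for infinitely many dyadic $r$. Let $h'\downarrow h$ and $p\downarrow H$. \qed

\pf{Theorem \ref{thH}}
Consider $\rho$ first. By Lemma \ref{lemup}, only $h\in[0,d/H]$ can occur, and the dimension is at most $Hh$. For $h>0$, the set $\{h_\rho<h\}$ is a countable union of sets of dimension less than $Hh$, so it is $\Hm^{Hh}$-null. If $0<h<d/H$, Lemma \ref{lemubi} shows that $U\cap\{h_\rho\le h\}$ has infinite $\Hm^{Hh}$ measure. If $h=d/H$, this set is all of $U$. Both cases give the lower bound. Finally, $U$ contains atoms, and $h_\rho=0$ at each of them.

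For $h_L$, take $k=1$ and write $\nu_z=\mu[\Phi,z]$. The subgradients of $\Phi(\cdot,z)$ are the first coordinates of the subgradients of $\Phi$. Hence $\nu_z(B(y,r))\le\diam\partial\Phi(B((y,z),r))$, and
\[
h_L(y,z)\le h_{\nu_z}(y).
\]
Lemma \ref{lemlow} gives $h_L\le1/H$ everywhere, and $h_L\ge0$ because $\Phi$ is locally Lipschitz. By Lemma \ref{lemL}, the dimension is at most $d-1+Hh$, and for $h>0$ the set $\{h_L<h\}$ is $\Hm^{d-1+Hh}$-null. This settles the case $h=1/H$.

By Lemmas \ref{lemsum} and \ref{lemlow}, the measure $\nu_z$ has index $H$ for almost every $z$. Let $0<h<1/H$ and $E=U\cap\{h_L\le h\}$. By Lemma \ref{lemubi}, the slice $E_z=\{y:(y,z)\in E\}$ has infinite $\Hm^{Hh}$ measure for a set of $z$ of positive measure. The slicing inequality \cite[Theorem 7.7]{Mat},
\[
\int^*\Hm^{s}(E_z)\,dz\le C\,\Hm^{d-1+s}(E),
\]
gives $\Hm^{d-1+Hh}(E)=\infty$, and the lower bound follows. For $h=0$, almost every line through $U$ in the direction $e_1$ carries an atom of $\nu_z$ in $U$. So $U\cap\{h_L=0\}$ projects onto a set of positive measure in $\R^{d-1}$. When $d=1$, no slicing is needed. \qed

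\section{Large deviation and Legendre multifractal spectra}

Divide $[0,1)^d$ into $n^d$ half-open cubes $Q$ of side $1/n$. Let $N_n^\varepsilon(\beta)$ be the number of those for which $n^{-\beta-\varepsilon}\le\rho(Q)\le n^{-\beta+\varepsilon}$. The large deviation spectrum, the scaling function and the Legendre spectrum of $\rho$ are
\[
f_g(\beta)=\lim_{\varepsilon\to0}\liminf_{n\to\infty}\frac{\log N_n^\varepsilon(\beta)}{\log n},\qquad
\tau(q)=\lim_{n\to\infty}\frac{\log\sum_Q\rho(Q)^q}{-\log n},
\]
\[
f_l(\beta)=\inf_{q\in\R}\big(q\beta-\tau(q)\big).
\]

\subsection{Main result}

\begin{theo}\label{thLD}
Almost surely, the limit $\tau(q)$ exists for every real $q$, and
\[
\tau(q)=\min\Big(0,\ \frac{dq}{H}-d\Big),\qquad
f_g(\beta)=f_l(\beta)=
\begin{cases}
H\beta&\text{if }0\le\beta\le d/H,\\
-\infty&\text{otherwise.}
\end{cases}
\]
\end{theo}

Thus $\tau$ has two linear pieces that meet at $q=H$. This is the bifractality found in \cite{AFNB} for $d=1$ and $H=1/2$. By Theorem \ref{thH}, the three spectra of $\rho$ agree. The strong multifractal formalism holds here, whereas it fails for the process with independent increments studied in \cite{LGLV}.

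\subsection{Proof}

We only use the fact that $\rho$ has index $H$, so a single event of probability one serves for all $\beta$ and $q$.

\medskip
\noindent$\bullet$ \underline{Large deviation spectrum.}
If $\beta<0$ or $\beta>d/H$, then $N_n^\varepsilon(\beta)=0$ for small $\varepsilon$ and large $n$, by local finiteness or by (B). For every $\theta$, inequality \eqref{sub} gives
\begin{equation}\label{count}
\#\{Q:\rho(Q)\ge n^{-\theta}\}\le Cn^{p\theta}.
\end{equation}
Hence $f_g(\beta)\le H\beta$. Any fixed atom in $[0,1)^d$ shows that $f_g(0)\ge0$.

Let $0<\varepsilon<\beta\le d/H$ and $r=n^{-H\beta/d}$, so that $r\ge1/n$. By Lemma \ref{lemdense}, at least $cr^{-d}=cn^{H\beta}$ grid cubes of side $r$ inside $[0,1)^d$ contain an atom of mass at least $r^{d/H+\varepsilon}\ge n^{-\beta-\varepsilon}$. Each $Q$ meets at most $2^d$ of these cubes. So at least $cn^{H\beta}$ cubes $Q$ satisfy $\rho(Q)\ge n^{-\beta-\varepsilon}$. By \eqref{count} with $p$ close to $H$, only $o(n^{H\beta})$ of them satisfy $\rho(Q)>n^{-\beta+\varepsilon}$. Therefore $N_n^\varepsilon(\beta)\ge cn^{H\beta}$ for all large $n$.

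\medskip
\noindent$\bullet$ \underline{Scaling function.}
For $q>H$, the sum $\sum_Q\rho(Q)^q$ is bounded above, by (A), and bounded below, because of any fixed atom. So $\tau(q)=0$.

For $0\le q\le H$, H\"older's inequality and \eqref{sub} bound the sum by $Cn^{d(1-q/p)}$. For $q<0$, property (B) bounds it by $Cn^{d-dq/H'}$. In both cases the sum is at least
\[
N_n^\varepsilon(d/H)\,n^{-dq/H-|q|\varepsilon}\ge cn^{d-dq/H-|q|\varepsilon}.
\]
Letting $p,H'\to H$ and $\varepsilon\to0$ gives $\tau(q)=dq/H-d$. The formula for $f_l$ follows by taking the infimum over $q$. \qed

\section{Regular Lagrangian points}

Let $\mathcal R$ be the set of points $a$ that achieve the maximum in the definition of $\Phi(x)$ for some $x$. It is the set where $\varphi$ touches its convex hull.

\subsection{Main result}

\begin{theo}\label{threg}
Almost surely, $\dim_H\mathcal R=dH$, and every bounded part of $\mathcal R$ has upper box dimension at most $dH$.
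\end{theo}

For $d=1$, the dimension formula is the theorem of Handa and Molchan. Our lower bound is the argument of \cite{Han}. The upper bound uses the insensitivity of persistence exponents to Cameron--Martin shifts, an idea found in \cite{AD,Mol}. The shift that we need is a rounded cone.

\begin{lem}\label{lemcone}
Let $\zeta$ be a smooth compactly supported function on $\R^d$. For $0<\eta\le1$ and $a_*\in\R^d$, the functions
\[
g(a)=\eta^H\,\zeta(a-a_*)\sqrt{|a-a_*|^2+\eta^2}
\]
are bounded in the Cameron--Martin space of $X$, uniformly in $\eta$ and $a_*$.
\end{lem}

\subsection{Proofs}

\pf{Lemma \ref{lemcone}}
The Cameron--Martin norm is a constant multiple of the Sobolev norm $\|g\|_\sigma=(\int|\widehat g|^2(1+|\xi|^2)^\sigma d\xi)^{1/2}$. Put $r_j=2^j\eta$. A smooth dyadic partition of unity around $a_*$ gives $g=\sum_{j\ge0}g_j$, where
\[
g_j(a)=\eta^Hr_j\,G_j\big((a-a_*)/r_j\big).
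\]
The functions $G_j$ are supported in $B_2$, their derivatives of each order are bounded uniformly, and $G_j=0$ unless $r_j\le C$. By scaling,
\[
\|g_j\|_\sigma\le C\eta^Hr_j^{1+d/2-\sigma}=C2^{-jH},
\]
and these bounds are summable. \qed

\pf{Theorem \ref{threg}}
Every $x$ has a maximizer $a$, and then $x=\nabla\varphi(a)$. So $\nabla\varphi$ maps $\mathcal R$ onto $\R^d$. Since $\nabla\varphi$ is locally $H'$-H\"older for all $H'<H$, we get $\dim_H\mathcal R\ge dH$.

The set $\mathcal R$ does not change when an affine function is added to $\varphi$. We may therefore take $\varphi=\chi-X$ and condition on $\chi$. Fix $R\ge2$ and $\eta\le1/8$, and let $\mathcal N$ be a maximal $\eta$-separated subset of $B_{R-1}$. For $a_*\in\mathcal N$ and a continuous function $f$, let $\mathcal V_{a_*}(f)$ be the Lebesgue measure of the set of $x$ such that all the minimizers of $b\mapsto f(b)-x\cdot b$ on $\overline B_R$ lie in $B(a_*,4\eta)$.

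When $f=\varphi$, each such $x$ belongs to $\nabla\varphi(B_R)$, and it is counted for a bounded number of points $a_*$. Hence
\begin{equation}\label{vol}
\sum_{a_*\in\mathcal N}\E\,\mathcal V_{a_*}(\varphi)\le C\,\E\sup_{B_R}|\nabla\varphi|^d<\infty,
\end{equation}
and this bound does not depend on $\eta$.

Suppose that $B(a_*,\eta)$ contains a point $a\in\mathcal R$, and let $x=\nabla\varphi(a)$, so that $a$ minimizes $b\mapsto\varphi(b)-x\cdot b$. Take $g$ as in Lemma \ref{lemcone}, with $\zeta=1$ on $B_{2R}$. Let $|\widetilde x-x|\le\eta^H/2$, and let $b\in\overline B_R$ satisfy $|b-a_*|\ge4\eta$. Then
\begin{align*}
(\varphi+g)(b)-(\varphi+g)(a)-\widetilde x\cdot(b-a)
&\ge\eta^H\Big(|b-a_*|-\sqrt2\,\eta-\frac{|b-a_*|+\eta}{2}\Big)\\
&\ge\eta^{1+H}\Big(\frac32-\sqrt2\Big)>0 .
\end{align*}
So $b$ is not a minimizer for $\varphi+g$ and $\widetilde x$. It follows that $\mathcal V_{a_*}(\varphi+g)\ge c\eta^{dH}$.

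By Lemma \ref{lemcone} and the Cameron--Martin formula, the law of $\varphi+g$ has a density with respect to the law of $\varphi$, and each moment of this density is bounded uniformly in $\eta$ and $a_*$. For any $\varepsilon\in(0,1)$, the inequalities of H\"older and Markov yield
\begin{align*}
\P\big(\mathcal R\cap B(a_*,\eta)\ne\emptyset\big)
&\le\P\big(\mathcal V_{a_*}(\varphi+g)\ge c\eta^{dH}\big)\\
&\le C\,\P\big(\mathcal V_{a_*}(\varphi)\ge c\eta^{dH}\big)^{1-\varepsilon}\\
&\le C\big(\eta^{-dH}\,\E\,\mathcal V_{a_*}(\varphi)\big)^{1-\varepsilon}.
\end{align*}
Sum over the $O(\eta^{-d})$ points of $\mathcal N$, using concavity and \eqref{vol}. The expected number of balls $B(a_*,\eta)$ that meet $\mathcal R$ is at most $C\eta^{-d\varepsilon-dH(1-\varepsilon)}$. Markov's inequality and the Borel--Cantelli lemma along $\eta=2^{-n}$ show that $\mathcal R\cap B_{R-1}$ has upper box dimension at most $dH$. \qed

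\begin{note}
Some authors call $a$ regular only when it is the unique maximizer for some $x$. The maximizer is unique for almost every $x$, so the proof of the lower bound applies to this smaller set, which also has dimension $dH$.
\end{note}

\section*{Appendix}

The following property of local nondeterminism, with its proof, goes back to Pitt \cite{Pitt}.

\begin{lem}\label{lempitt}
Let $\theta>0$, and let $Y$ be a stationary centred Gaussian field on $\R^d$ with spectral density $(1+|\xi|^2)^{-(d+\theta)/2}$. There is $c>0$ such that, for all real $\lambda_j$ and all points $a,a_1,\dots,a_n$,
\[
\Var\Big(Y(a)-\sum_j\lambda_jY(a_j)\Big)\ge c\,r^\theta,\qquad r=\min\big(1,\min_j|a-a_j|\big).
\]
\end{lem}

\begin{proof}
Assume $r>0$. Choose a smooth function $\omega$ supported in $B_1$ with $\omega(0)=1$. Write $\omega(v)=\int e^{i\xi\cdot v}\widetilde\omega(\xi)\,d\xi$, where $\widetilde\omega$ is in the Schwartz class. Since $\omega((a_j-a)/r)=0$ for all $j$,
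\[
1=\int\Big(1-\sum_j\lambda_je^{i\xi\cdot(a_j-a)}\Big)r^d\,\widetilde\omega(r\xi)\,d\xi .
\]
By the Cauchy--Schwarz inequality, $1$ is at most the variance in the statement multiplied by
\[
\int r^{2d}|\widetilde\omega(r\xi)|^2(1+|\xi|^2)^{(d+\theta)/2}\,d\xi\le Cr^{-\theta}. \qedhere
\]
\end{proof}

The packing of prisms in Lemma \ref{lemkey} is a Gaussian relative of Steiner's formula, in which the faces of a polytope are thickened along their normal cones. Related links between Gaussian maxima and intrinsic volumes, originating with Sudakov and Tsirelson, are discussed in \cite{Vit}.

\end{document}
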